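\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\MT}{\mathrm{MT}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
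\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Mixed Tate motives with quadratic singularities are polylogarithmic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Goncharov's universality conjecture predicts that multiple polylogarithms with arguments in a field $K$ account for all mixed Tate motives over $K$. It was recently proved for number fields $k$. We prove it, in every weight, for the mixed Tate motives over $k(t)$ whose singular points have degree at most two over $k$. Correlators of quadratic polynomials suffice, and no extension of $k$ is needed. In particular, the conjecture holds in full for the rational function field over the real algebraic numbers. By the same method, every homotopy invariant iterated integral of logarithmic forms on the complement of a plane arrangement of lines and conics is a polynomial in multiple polylogarithms of rational functions.
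\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\MT(K)$ be the category of mixed Tate motives over a field $K$, with rational coefficients, and let $\sM(K)$ be its graded Lie coalgebra. When $K$ satisfies Beilinson--Soul\'e vanishing, this category can be built from algebraic cycles \cite{BK} or inside the triangulated category of motives \cite{Le}, with the same result (see \cite{EL}). This applies to number fields $k$ and to the rational function fields $k(t)$.

The standard source of mixed Tate motives is the fundamental group of a punctured line, whose periods are multiple polylogarithms. One wants to know whether there are any others. For the lines $\mathbb{G}_m-\mu_N$, this question motivates the graph cycles of Agarwala and Patashnick \cite{AP}. When $N$ is a power of $2$ or $3$, these lines generate the whole cyclotomic category of level $N$ \cite{Br3,De,Hi}. Goncharov's universality conjecture \cite[Conjecture 17(a)]{Go1} says that nothing is ever missed once all punctures in $K$ are allowed. That is, $\sM(K)$ should be spanned by multiple polylogarithms with arguments in $K$.

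Kupers, Rudenko and Sierra \cite{KRS1,KRS2} have proved the conjecture for number fields. Their proof uses the Borel--Yang computation of the cohomology of $\mathrm{GL}_n(k)$, which has no known counterpart for $k(t)$. For $k(t)$ the conjecture follows from \cite{EL,KRS2} for motives whose singular points are all rational, and from \cite{Su,KRS1} in weight at most three. We know of no earlier result in arbitrary weight that allows a singular point of degree greater than one.

The difficulty is one of descent. For instance, let $a,b\in\Q$ and put
\[
g_{a,b}(t)=\frac{(t-a)(t-b)}{ab-1-(a+b)t}.
\]
This function equals $1$ at $t=\pm i$, so its Kummer motive splits there. As a result,
\begin{equation}\label{example}
\int \log g_{a_1,b_1}\cdots\log g_{a_m,b_m}\;d\log(t^2+1)
\end{equation}
is a period of a mixed Tate motive over $\Q(t)$. Partial fractions express it through polylogarithms over $\Q(i)(t)$, but the conjecture asks for an expression that does not involve $i$. The same problem arises for iterated integrals in two variables as soon as their singularities are not linearly reducible in the sense of \cite{Br2}. Square roots then appear in the arguments.

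In this paper we solve this problem for singular points of degree two. Theorem \ref{motivic} shows that the class of every framed mixed Tate motive over $k(t)$ whose singular points have degree at most two is a linear combination of correlators
\[
C(z_0,\dots,z_n),\qquad z_i\in k[t],\quad \deg z_i\le 2 .
\]
Here correlators are the cyclically symmetric form of multiple polylogarithms. There is no restriction on the weight, on the number of singular points, or on their quadratic residue fields. This proves the universality conjecture for the rational function field over the real algebraic numbers (Corollary \ref{real}). Theorem \ref{conics} is the geometric counterpart: iterated integrals on the complement of any arrangement of lines and conics in $\C^2$ are polynomials in multiple polylogarithms of rational functions. We do not reach the full conjecture for $\Q(t)$, since our argument stops at singular points of degree three.

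We filter by the degree of the singular points. This idea is due to Milnor \cite{Mi} and Bass--Tate \cite{BT}. Rudenko \cite{Ru} applied it to the last terms of the polylogarithmic complexes, and Bolbachan \cite{Bo} worked out the resulting norm map for quadratic extensions. To carry it out in all weights, we replace integration along the $t$-line by integration along an auxiliary line over $k(t)$, punctured at the monic quadratic polynomials. A Fox calculus argument reduces the faithfulness of the Galois action on this line to the computation of the stabilizer of one path for each singular point. We compute this stabilizer by lifting the defining relations among polylogarithms over the residue field to functional equations of degree two.

Section \ref{correlators} recalls the presentation of Kupers, Rudenko and Sierra and draws two consequences from it. Section \ref{line} introduces the auxiliary line and proves the faithfulness criterion, Proposition \ref{criterion}. In Section \ref{quadratic} we compute the stabilizers and obtain a general spanning theorem, Theorem \ref{main}. Section \ref{applications} applies it to motives and to symbols. Section \ref{outlook} describes what is left open.

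\section{Correlators and their relations}\label{correlators}

In this section we fix notation for correlators and prove two identities. All fields have characteristic zero. Unless another field is named, linear algebra is over $\Q$.

\subsection{A review of the Goncharov Lie coalgebra}

We follow \cite{KRS1}, in the notation of \cite{Ao}. Write $[ij]=[ji]$ for the edges of the complete graph on $\{0,\dots,n\}$. The \emph{universal symbol} is defined by $S(0,1)=[01]$ and
\[
S(0,\dots,n)=\sum_{i=1}^{n}S(0,\dots,\widehat{i},\dots,n)\otimes[i,i+1]-\sum_{i=1}^{n-1}S(0,\dots,\widehat{i+1},\dots,n)\otimes[i,i+1],
\]
where $n+1$ is read as $0$. Expand it as
\[
S(0,\dots,n)=\sum_T\sgn(T)\,[i_1j_1]\otimes\dots\otimes[i_nj_n].
\]
We use three of its properties.
\begin{enumerate}
\item[(S1)] The edges of each $T$ form a spanning tree.
\item[(S2)] The only $T$ whose edges all contain $0$ is $([01],\dots,[0n])$, and its sign is $+1$.
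\item[(S3)] The tensor is integrable when $[ij]$ is read as $d\log(s_i-s_j)$. Equivalently \cite{Ko}, it is a linear form on the enveloping algebra of the holonomy Lie algebra of the braid arrangement.
\end{enumerate}
The first two follow from the recursion. The third holds because the recursion is the differential equation of the hyperlogarithm $I(\infty;s_1,\dots,s_n;s_0)$.

A tuple $x=(x_0,\dots,x_n)$ is \emph{diagonal} if its entries are all equal. For two tuples $x$ and $y$, put
\[
(x/y)_T=\Bigl(0,\frac{x_{i_1}-x_{j_1}}{y_{i_1}-y_{j_1}},\dots,\frac{x_{i_n}-x_{j_n}}{y_{i_n}-y_{j_n}}\Bigr).
\]
Sums over $T$ always omit the terms in which a denominator vanishes. By (S1), if $x$ is not diagonal then neither is $(x/y)_T$.

\begin{dfn}\label{Gdef}
For a field $K$, the space $\sG_n(K)$ is generated by the \emph{correlators} $C(x)$, for non-diagonal $x\in K^{n+1}$, subject to the following relations.
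\begin{enumerate}
\item[(R1)] $C(x_0+b,\dots,x_n+b)=C(x_0,\dots,x_n)$.
\item[(R2)] $C(x_0,\dots,x_n)=C(x_1,\dots,x_n,x_0)$.
\item[(R3)] For fixed $x_0$, the map $x_1\otimes\dots\otimes x_n\mapsto C(x_0,\dots,x_n)$ kills nontrivial shuffle products.
\item[(R4)] $C(x)-C(y)=\sum_T\sgn(T)\,C\bigl((x/y)_T\bigr)$ for non-diagonal $x,y$.
\end{enumerate}
We put $C(x)=0$ for diagonal $x$.
\end{dfn}

This is the presentation of the Goncharov Lie coalgebra $\sG(K)$ in \cite[Theorem C.a]{KRS1}. One has $\sG_1(K)=K^\times\otimes\Q$, with $C(a,b)=b-a$. Correlators and multiple polylogarithms span the same space. Modulo products, iterated integrals are given by
\begin{equation}\label{IC}
I(a;s_1,\dots,s_n;b)=C(b,s_1,\dots,s_n)-C(a,s_1,\dots,s_n).
\end{equation}

\begin{dfn}
A \emph{realization} over $K$ is a positively graded Lie coalgebra $\sL$ together with a graded linear map $\sG(K)\to\sL$ such that, in $\sL$ and for every tuple,
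\begin{equation}\label{cobracket}
\delta C(x_0,\dots,x_n)=\sum_{j=0}^n\sum_{i=1}^{n-1}C(x_j,x_{j+1},\dots,x_{j+i})\wedge C(x_j,x_{j+i+1},\dots,x_{j+n}).
\end{equation}
Indices are read modulo $n+1$.
\end{dfn}

Goncharov's motivic correlators over a number field, and his Hodge correlators over $\C$, satisfy \eqref{cobracket} \cite{Go2,Go3}. They satisfy (R1)--(R4) by \cite[Theorem D]{KRS1}, so they are realizations. Our main arithmetic input is the following result.

\begin{thm}[{\cite[Theorem A]{KRS2}}]\label{KRS}
For a number field $k$, the motivic realization $\sG(k)\to\sM(k)$ is an isomorphism.
\end{thm}

Both sides commute with filtered colimits, so this holds for every algebraic extension of $\Q$.

\subsection{Two consequences of the decomposition relation}

The first lemma lets us deduce (R4) for one tuple $y$ from (R4) for simpler tuples. It expresses the compatibility of the decomposition operators of \cite{CRR,KRS1}, and we include a direct proof.

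\begin{lem}\label{direction}
Let $E$ be a field, and let $\lambda$ be a $\Q$-valued function on the non-diagonal tuples of $E^{n+1}$ that satisfies (R1)--(R3). Put
\[
R(x,y)=\lambda(x)-\lambda(y)-\sum_T\sgn(T)\,\lambda\bigl((x/y)_T\bigr).
\]
Then for all non-diagonal $x,y,z$,
\begin{equation}\label{tetra}
R(x,y)=R(x,z)-R(y,z)+\sum_T\sgn(T)\,R\bigl((x/z)_T,(y/z)_T\bigr).
\end{equation}
\end{lem}

\begin{proof}
Let $V\subset E^{n+1}$ be the $E$-span of the vectors $e_i-e_j$. Non-diagonal tuples define nonzero linear forms on $V$. If the differences of $w_0,\dots,w_n$ span $V$, let $S(w_0,\dots,w_n)$ be the universal symbol with $[ij]$ replaced by the line $E(w_i-w_j)$. Put $w^T_l=(e_{i_l}-e_{j_l})/(z_{i_l}-z_{j_l})$, so that $z(w^T_l)=1$, and consider
\[
W=S(e_0,\dots,e_n)-\sum_T\sgn(T)\,S(0,w_1^T,\dots,w_n^T).
\]
We claim that $W$ is a sum of shuffle products.

Call a line \emph{horizontal} if $z$ vanishes on it. By (S1), the letters of each word of $W$ span $V$, so no word has only horizontal letters. By (S2), the words with no horizontal letter cancel.

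Let $\fh$ be the holonomy Lie algebra of the finite set of lines that occur. It has generators $t_L$ and relations $[t_L,\sum_{L'\subset\Pi}t_{L'}]=0$ for the planes $\Pi\supset L$. It maps to the holonomy Lie algebra of any subset of the lines, so by (S3) the tensor $W$ is a linear form on $U\fh$. A plane through a non-horizontal line contains only one horizontal line. Hence the relations show that the subalgebra $\fh'$ generated by the non-horizontal $t_L$ is an ideal. Therefore $\fh=\fh'+\fh''$, where $\fh''$ is generated by the horizontal $t_L$. Since $W$ vanishes on both summands, it vanishes on all Lie polynomials. This proves the claim.

Now send a word $Ew_1\otimes\dots\otimes Ew_n$ to $\lambda\bigl(0,x(w_1)/y(w_1),\dots,x(w_n)/y(w_n)\bigr)$ if the $w_l$ span $V$ and no $y(w_l)$ vanishes, and to $0$ otherwise. By (R3) this linear form kills shuffle products, so it kills $W$. That is,
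\[
\sum_T\sgn(T)\,\lambda\bigl((x/y)_T\bigr)=\sum_{T,T'}\sgn(T)\sgn(T')\,\lambda\Bigl(\bigl((x/z)_T/(y/z)_T\bigr)_{T'}\Bigr).
\]
All other terms of \eqref{tetra} cancel in pairs.
\end{proof}

The second lemma extends to all weights the familiar formula for the dilogarithm of a rational function (see \cite{Za}).

\begin{lem}\label{split}
If $\Omega$ is algebraically closed, then $\sG_n(\Omega(t))$ is spanned by the image of $\sG_n(\Omega)$ and the elements $C(t,s_1,\dots,s_n)$ with $s_i\in\Omega$.
\end{lem}

\begin{proof}
This is clear for $n=1$. For $n\ge2$ we have $C(0,\mu,\dots,\mu)=0$ by (R3), so (R4) gives $C(\mu x)=C(x)$. We may therefore assume that the $x_i$ are polynomials of degree at most $D$, and we use induction on $D\geq 1$.

Let $y$ be the tuple of coefficients of $t^D$. If $y$ is diagonal, (R1) lowers $D$. Otherwise (R4) reduces us to the case $x=(0,Q_1,\dots,Q_n)$, with each $Q_i$ monic of degree $D$. If $D=1$, then $C(x)$ has the required form, by translation and scaling by $-1$. If $D\ge2$, write $Q_i=(t+m_i)U_i$ and apply (R4) with $y=(0,t+m_1,\dots,t+m_n)$. The ratios that occur are $U_i$ and $(Q_i-Q_j)/(m_i-m_j)$, which have degree less than $D$.
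\end{proof}

\section{An auxiliary punctured line}\label{line}

Throughout this section and the next, $F$ is a field and $\sL$ is a realization over $K=F(t)$. We assume that $\sL_1$ is the quotient of $K^\times\otimes\Q$ by a subspace of $F^\times\otimes\Q$. A \emph{prime} is a monic irreducible polynomial in $F[t]$.

Let $\fg$ be the graded dual of $\sL$. It is a Lie algebra in the category of graded linearly compact vector spaces. Subspaces are understood to be closed, and tensor products to be completed. This category is dual to that of graded vector spaces, so exact sequences split, and the Poincar\'e--Birkhoff--Witt theorem (PBW) and Lie algebra homology are available as usual. The valuation at a prime $p$ is an element $v_p\in\fg_1$.

\begin{dfn}\label{unram}
For a set $\Sigma$ of primes, let $\fg^\Sigma$ be the quotient of $\fg$ by the ideal generated by the $v_p$ with $p\notin\Sigma$, and let $\sL^\Sigma\subset\sL$ be its dual. When $\Sigma$ is the set of all primes of degree at most $d$, write $\fg^d$ and $\sL^d$.
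\end{dfn}

Thus $\sL^\Sigma$ is the largest graded Lie subcoalgebra whose weight one part is killed by these $v_p$. By \eqref{cobracket}, correlators of polynomials of degree at most $d$ lie in $\sL^d$.

\subsection{The Galois action}

Fix $d\ge1$. Let $A$ be the set of all monic polynomials of degree $d$, reducible or not. Let $\Phi$ be the free Lie algebra on $\prod_{q\in A}\Q X_q$, with each $X_q$ of weight one. One should think of $\Phi$ as the fundamental Lie algebra of the line $\mathbb{A}^1_K-A$. For $\sigma\in\fg^d_n$ and $a\in A\cup\{0\}$, put
\[
c_a(\sigma)=\sum_{q_1,\dots,q_n\in A}\sigma\bigl(C(a,q_1,\dots,q_n)\bigr)\,X_{q_1}\cdots X_{q_n}.
\]
This lies in $\Phi$ by (R3). Differences of elements of $A$ have degree less than $d$. Hence, for $q\in A$, the element $c_q(\sigma)$ depends only on the image $\bar\sigma$ of $\sigma$ in $\fg^{d-1}$. Let $D_\sigma$ be the derivation of $\Phi$ given by $X_q\mapsto[X_q,c_q(\sigma)]$.

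The next lemma is the usual description of the Galois action by the special derivations of Ihara and Drinfeld (compare \cite{Go3}).

\begin{lem}\label{action}
The derivations $D_\sigma$ define an action of $\fg^{d-1}$ on $\Phi$. Put $\fb=\Phi\rtimes\fg^{d-1}$. The maps
\[
\rho:\fg^d\to\fb,\quad\sigma\mapsto c_0(\sigma)+\bar\sigma,\qquad\qquad\rho_q:\fg^{d-1}\to\fb,\quad\sigma\mapsto c_q(\sigma)+\sigma
\]
are homomorphisms. The image $\fz_q$ of $\rho_q$ is a complement to $\Phi$ and commutes with $X_q$. If $p$ is a prime of degree $d$, then $\rho(v_p)=X_p$.
\end{lem}

\begin{proof}
Evaluate $[\sigma,\sigma']$ on $C(a,q_1,\dots,q_n)$ using \eqref{cobracket} and (R2). The terms with $j=0$ give $[c_a(\sigma),c_a(\sigma')]$. The terms with $j\ge1$ and $j+i\le n$ replace a letter $X_q$ of $c_a(\sigma')$ by $X_qc_q(\sigma)$. The terms with $j+i>n$ replace it by $-c_q(\sigma)X_q$. Both kinds are antisymmetrized in $\sigma$ and $\sigma'$. Hence
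\[
c_a([\sigma,\sigma'])=[c_a(\sigma),c_a(\sigma')]+D_\sigma c_a(\sigma')-D_{\sigma'}c_a(\sigma).
\]
Taking $a=q$ and using the Jacobi identity gives $[D_\sigma,D_{\sigma'}]=D_{[\sigma,\sigma']}$. The same formula then says that $\rho$ and $\rho_q$ are homomorphisms. Finally, $[\rho_q(\sigma),X_q]=[c_q(\sigma),X_q]+D_\sigma X_q=0$, and $c_0(v_p)=\sum_qv_p(q)X_q=X_p$.
\end{proof}

\subsection{Conjugates of a generator}

Let $\fa\subset\fb$ be a graded subalgebra, and put $\fr=\fa\cap\Phi$. Let $P\subset A$ be a set such that $X_p\in\fr$ for all $p\in P$. Define
\[
\fs_p=\fr+(\fa\cap\fz_p),\qquad W_p=U\fa/(U\fa)\fs_p .
\]
The subalgebra $\fs_p$ kills the class of $X_p$ in $H_1(\fr)=\fr/[\fr,\fr]$. We show that these are the only relations among the conjugates of the $X_p$. The tool is the Lie algebra form of Fox's derivatives \cite{Fox}.

\begin{lem}\label{fox}
The map $\prod_{p\in P}W_p\to H_1(\fr)$ given by $(u_p)\mapsto\sum_p\ad(u_p)X_p$ is injective.
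\end{lem}

\begin{proof}
The sum converges because every word of $\ad(u_p)X_p$ contains the letter $X_p$. Let $B=U\Phi$. Its augmentation ideal is $B_+=\prod_{q\in A}BX_q$. By PBW, $U\fb=B\oplus(U\fb)\fz_p$. The projection $\pi_p:U\fb\to B$ is a map of coalgebras and of left $B$-modules. Since $\fz_p$ commutes with $X_p$, we have $\ad(u)X_p=\ad(\pi_pu)X_p$.

Write the coproduct as $u\mapsto\sum u'\otimes u''$. The identity $bX=\sum(\ad(b')X)\,b''$ in $B$ gives, for $u\in U\fa$,
\[
\pi_p(u)X_p=\sum\bigl(\ad(u')X_p\bigr)\,\pi_p(u'')\equiv\ad(u)X_p\pmod{\fr B_+}.
\]
Here we used that $\ad(u')X_p\in\fr$. Now $[\fr,\fr]\subset\fr B_+=\prod_q\fr BX_q$. So if $(u_p)$ lies in the kernel, then $\pi_p(u_p)\in\fr B$ for every $p$.

It remains to see that $\pi_p$ induces an injection $W_p\to B/\fr B$. This map is well defined because $(U\fa)\fr=\fr(U\fa)$. It is a map of connected graded coalgebras, so it is enough to check injectivity on primitive elements. By PBW, the map on primitive elements is $\fa/\fs_p\to\Phi/\fr$. If $\alpha\in\fa$ and $\pi_p(\alpha)=r\in\fr$, then $\alpha-r\in\fa\cap\fz_p$. Hence $\alpha\in\fs_p$.
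\end{proof}

We can now state the criterion. The equation $c_0(\sigma)=c_p(\sigma)$ in it says that $\sigma$ fixes the path from $0$ to the puncture $p$.

\begin{prop}\label{criterion}
Let $P_0$ be a set of primes of degree $d$, and let $\Sigma$ consist of $P_0$ and all primes of smaller degree. Suppose that, for every $p\in P_0$ and every homogeneous $\sigma\in\fg^d$ with $c_0(\sigma)=c_p(\sigma)$, some element of $\fg^d$ commutes with $v_p$ and has the same image as $\sigma$ in $\fg^{d-1}$. Then
\[
\sL^\Sigma\subset\sL^{d-1}+\operatorname{span}\{C(0,q_1,\dots,q_n):q_i\in A\}.
\]
\end{prop}

\begin{proof}
Let $P$ be the set of all primes of degree $d$. Let $\fk$ and $\fn$ be the ideals of $\fg^d$ generated by the $v_p$ with $p\in P$ and with $p\in P-P_0$ respectively. Then $\fg^d/\fk=\fg^{d-1}$ and $\fg^d/\fn=\fg^\Sigma$. The annihilator of the right hand side of the assertion is $\ker\rho$. So we must show that $\ker\rho\subset\fn$.

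Apply Lemma \ref{fox} to $\fa=\rho(\fg^d)$. Then $\fr=\rho(\fk)$, and we put $\fm=\rho(\fn)$. Since $\ker\rho\subset\fk$, it suffices to prove that $\fk/\fn\to\fr/\fm$ is an isomorphism.

The ideal $\fr$ of $\fa$ is generated by the $X_p$ with $p\in P$, so the lemma gives $H_1(\fr)=\prod_PW_p$. The product over $P-P_0$ maps onto $\fm/[\fr,\fm]$. Therefore $\fm/[\fr,\fm]$ injects into $H_1(\fr)$, with image this product. Moreover $H_2(\fr)=0$, because $B$ is free over $U\fr$ and so $B_+\to B$ is a free resolution of $\Q$. The exact sequence
\[
H_2(\fr)\to H_2(\fr/\fm)\to\fm/[\fr,\fm]\to H_1(\fr)\to H_1(\fr/\fm)\to0
\]
now shows that $H_2(\fr/\fm)=0$ and $H_1(\fr/\fm)=\prod_{P_0}W_p$.

On the other side, the classes of the $v_p$ with $p\in P_0$ generate $H_1(\fk/\fn)$ as a $\fg^d$-module. We have
\[
\rho^{-1}(\fs_p)=\fk+\{\sigma:c_0(\sigma)=c_p(\sigma)\}.
\]
By hypothesis, this is contained in the sum of $\fk$ and the centralizer of $v_p$. So it kills the class of $v_p$. We obtain a surjection $\prod_{P_0}W_p\to H_1(\fk/\fn)$ whose composite with the map to $H_1(\fr/\fm)$ is bijective.

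Thus $\fk/\fn\to\fr/\fm$ is bijective on $H_1$ and surjective on $H_2$. By the argument of Stallings \cite{St}, such a map of positively graded Lie algebras is an isomorphism.
\end{proof}

\section{Singular points of degree two}\label{quadratic}

In this section we study the elements $\sigma$ that fix the path from $0$ to $p$. We show that on correlators of small degree they factor through reduction modulo $p$.

\begin{lem}\label{remainder}
Let $p\in A$ and $\sigma\in\fg^d_n$ satisfy $c_0(\sigma)=c_p(\sigma)$. Let $Z$ be a tuple of polynomials of degree at most $d$, and let $z$ be the tuple of their remainders modulo $p$. If $z$ is not diagonal, then $\sigma(C(Z))=\sigma(C(z))$.
\end{lem}

\begin{proof}
Write $Z=z+py$ with $y\in F^{n+1}$. If $y$ is diagonal, use (R1). Otherwise apply (R4) to the pairs $(Z,y)$ and $(z,y)$. We have $(Z/y)_T=(0,q_1,\dots,q_n)$ with $q_l\in A$, and $(z/y)_T$ is a translate of $(p,q_1,\dots,q_n)$. By assumption, $\sigma$ takes the same value on these two correlators.
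\end{proof}

\begin{prop}\label{stabilizer}
Let $p$ be a prime of degree $d=2$. Put $E=F[t]/(p)$, and let $\theta\in E$ be the class of $t$. If $\sigma\in\fg^2_n$ satisfies $c_0(\sigma)=c_p(\sigma)$, then there is a linear form $\lambda$ on $\sG_n(E)$ such that
\[
\sigma(C(z))=\lambda\bigl(C(z(\theta))\bigr)
\]
for every tuple $z$ of polynomials of degree at most one.
\end{prop}

\begin{proof}
Every tuple in $E^{n+1}$ is $z(\theta)$ for exactly one such $z$. So the formula defines a function $\lambda$ on tuples, and it satisfies (R1)--(R3). In the notation of Lemma \ref{direction}, we must show that $R(x,y)=0$. By Lemma \ref{remainder},
\begin{equation}\label{lift}
\lambda(Z(\theta))=\sigma(C(Z))\quad\text{whenever all $\deg Z_i\le2$ and $Z(\theta)$ is not diagonal.}
\end{equation}

First suppose that $y\in F^{n+1}$. Lift $x$ to a tuple $X$ of polynomials of degree at most one. All entries in the relation (R4) for $(X,y)$ have degree at most one. Applying $\sigma$ gives $R(x,y)=0$.

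Next suppose that $y=(0,\theta+m_1,\dots,\theta+m_n)$ with $m_i\in F$. We may assume that $x_0=0$. This time we lift the quotients $x_i/y_i$, to polynomials $u_i$ of degree at most one. Put
\[
Y=(0,t+m_1,\dots,t+m_n),\qquad X=(0,u_1Y_1,\dots,u_nY_n).
\]
Then $X(\theta)=x$ and $Y(\theta)=y$. Also $Y_i=Y_j$ exactly when $y_i=y_j$, so the same terms are omitted from (R4) for $(X,Y)$ and for $(x,y)$. The ratios in $(X/Y)_T$ are $u_i$ and $(X_i-X_j)/(m_i-m_j)$. They are polynomials of degree at most two, and $(X/Y)_T$ reduces to the non-diagonal tuple $(x/y)_T$. Hence \eqref{lift} applies to every term of (R4) for $(X,Y)$, and $R(x,y)=0$.

In general, write $y=y'+\theta z$ with $y',z\in F^{n+1}$. If $z$ is diagonal, then $y$ is a translate of $y'$ and the first case applies. Otherwise use \eqref{tetra}. The terms $R(x,z)$ and $R(y,z)$ vanish by the first case. Each $(y/z)_T$ has the form $(0,\theta+m_1,\dots,\theta+m_n)$, so the remaining terms vanish by the second case.
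\end{proof}

To use Proposition \ref{criterion}, we need such linear forms $\lambda$ to come from the decomposition group at $p$. We give this property a name.

\begin{dfn}\label{tame}
Let $p$ be a prime of degree one or two, with residue field $E=F(\theta)$. An element $\sigma\in\fg_n$ \emph{matches} a linear form $\lambda$ on $\sG_n(E)$ if $\sigma(C(z))=\lambda(C(z(\theta)))$ for every tuple $z$ of polynomials of degree less than $\deg p$. The prime $p$ is \emph{tame} if every $\lambda$ that is matched by some element of $\fg$ is matched by one that commutes with $v_p$.
\end{dfn}

\begin{thm}\label{main}
Suppose that $\sL^0$ is spanned by correlators with entries in $F$. Let $\Sigma$ be a set of tame primes of degree at most two that contains all primes of degree one. Then $\sL^\Sigma$ is contained in the span of the correlators of polynomials of degree at most two.
\end{thm}

\begin{proof}
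We apply Proposition \ref{criterion} twice. Take $d=1$ first, and let $p$ be a linear prime. Any $\sigma\in\fg_n$ matches its own restriction to $\sG_n(F)$. Since $p$ is tame, an element commuting with $v_p$ matches the same linear form. It agrees with $\sigma$ on $\sL^0$. So the proposition applies, and $\sL^1$ is spanned by correlators of polynomials of degree at most one.

Now take $d=2$. Let $p\in\Sigma$ be quadratic, and let $\sigma\in\fg^2_n$ satisfy $c_0(\sigma)=c_p(\sigma)$. By Proposition \ref{stabilizer}, any lift of $\sigma$ to $\fg$ matches some $\lambda$. So does an element commuting with $v_p$. By the first step, the two agree on $\sL^1$. Proposition \ref{criterion} gives the result.
\end{proof}

\section{Motives and symbols}\label{applications}

We now check the hypotheses of Theorem \ref{main} in two realizations.

\subsection{Mixed Tate motives over $k(t)$}

Let $k$ be an algebraic extension of $\Q$, and let $K$ be $k$ or $k(t)$. We recall the facts that we need about $\sM(K)$.
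\begin{enumerate}
\item[(M1)] In weight $n$, the space $H^1(\sM(K))$ of primitive elements is $K^{(n)}_{2n-1}(K)_\Q$, and $H^2(\sM(K))$ embeds naturally in $K^{(n)}_{2n-2}(K)_\Q$ \cite{Le}. By localization and Borel's theorem, the primitive elements of $\sM(k(t))$ of weight at least two come from $k$.
\item[(M2)] The coalgebra $\sM(\bar k(t))$ is the colimit of the Lie coalgebras of the categories $\MT(U)$, where $U$ is the complement of finitely many rational points in the affine line over a number field. In particular, each element has a value in $\sM(\bar k)$ at all but finitely many $b\in\bar k$. Evaluation respects the cobracket.
\item[(M3)] For such a $U$, the kernel of the map from the Tannaka group of $\MT(U)$ to that of the ground field is the unipotent fundamental group of $U$ \cite[Theorem 1]{EL}. Its Lie algebra is generated in weight one.
\item[(M4)] The construction of motivic path torsors in \cite{DG}, applied over the base $U$, gives an element of $\sM(\bar k(t))$ whose value at $b$ is $I(a;s_1,\dots,s_n;b)$. Here $a\in U$, and the $s_i$ are punctures.
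\end{enumerate}

\begin{lem}\label{descent}
Let $\bar K$ be $\bar k$ or $\bar k(t)$ respectively. The map $\sM(K)\to\sM(\bar K)$ is injective. Its image is the largest graded subcoalgebra that is fixed pointwise by $\mathrm{Gal}(\bar k/k)$.
\end{lem}

\begin{proof}
Rational $K$-theory satisfies Galois descent. So by (M1) the map is injective on primitive elements, and therefore injective. It is also injective on $H^2$. Let $\alpha$ lie in a subcoalgebra that is fixed pointwise. By induction on the weight, $\delta\alpha$ is a cocycle in $\Lambda^2\sM(K)$. Its class vanishes over $\bar K$, so $\delta\alpha=\delta\alpha_0$ with $\alpha_0\in\sM(K)$. Then $\alpha-\alpha_0$ is primitive and invariant, so it comes from $K$.
\end{proof}

\begin{lem}\label{realization}
For every tuple $x$ in $k(t)$, there is a unique element $C(x)\in\sM(k(t))$ whose value at almost every $b\in\bar k$ is $C(x(b))$. These elements make $\sM(k(t))$ a realization.
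\end{lem}

\begin{proof}
Suppose first that $k=\bar k$. Existence follows from Lemma \ref{split}, \eqref{IC} and (M4), because an identity in $\sG(\bar k(t))$ specializes at all but finitely many $b$.

We claim that evaluation at $b$ is injective on any given finite dimensional graded subcoalgebra, for infinitely many $b$. It is enough to check this on primitive elements, and so by (M1) in weight one. There we need finitely many numbers $b-s$ to be multiplicatively independent modulo finitely many given constants. This is arranged by making $b$ congruent to each $s$ at a different large prime. Uniqueness, the relations (R1)--(R4) and formula \eqref{cobracket} now follow from the corresponding facts over $\bar k$.

For general $k$, uniqueness shows that the correlators with entries in $k(t)$ span a subcoalgebra fixed pointwise by the Galois group. Lemma \ref{descent} applies.
\end{proof}

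As in \cite{DG}, call an object of $\MT(k(t))$ \emph{unramified} at a prime $p$ if $v_p$ kills the classes in $k(t)^\times\otimes\Q$ of all its Kummer subquotients. This holds, for instance, if the motive extends over the point $p$. The other primes are its \emph{singular points}. If they all have degree at most $d$, then the class of any framing of the motive lies in $\sM(k(t))^d$.

\begin{thm}\label{motivic}
Let $k$ be a number field, or any algebraic extension of $\Q$. Then $\sM(k(t))^2$ is spanned by the correlators $C(z_0,\dots,z_n)$ with $z_i\in k[t]$ of degree at most two. In particular, the class of every framed mixed Tate motive over $k(t)$ whose singular points have degree at most two is a linear combination of multiple polylogarithms with arguments in $k(t)$.
\end{thm}

\begin{proof}
Consider first the realization $\sM(\bar k(t))$, with dual $\bar\fg$, and take $d=1$. By (M3), the kernel of $\bar\fg\to\sM(\bar k)^*$ is generated as a Lie algebra by the $v_{t-s}$. Hence $\sM(\bar k(t))^0=\sM(\bar k)$. The map $\rho$ sends these generators to the free generators of $\Phi$, so $\rho:\bar\fg\to\fb$ is an isomorphism.

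Now let $\sL=\sM(k(t))$. Then $\sL^0$ is a subcoalgebra of $\sM(\bar k)$ that is fixed pointwise by the Galois group. By Lemma \ref{descent} it equals $\sM(k)$, which is spanned by correlators by Theorem \ref{KRS}.

It remains to show that every prime $p$ of degree at most two is tame. Let $\theta\in\bar k$ be a root of $p$, and let $\lambda$ be a linear form on $\sG_n(k(\theta))$. By Theorem \ref{KRS} and Lemma \ref{descent}, this space embeds in $\sM_n(\bar k)$. Extend $\lambda$ to $\sM_n(\bar k)$, and put
\[
\hat\sigma=\rho^{-1}\bigl(\rho_{t-\theta}(\lambda)\bigr)\in\bar\fg .
\]
By Lemma \ref{action}, $\hat\sigma$ commutes with $v_{t-\theta}$. It restricts to $\lambda$ on $\sM_n(\bar k)$, and it satisfies $c_0(\hat\sigma)=c_{t-\theta}(\hat\sigma)$. Lemma \ref{remainder}, applied over $\bar k$, gives $\hat\sigma(C(z))=\lambda(C(z(\theta)))$ for every tuple $z$ in $k[t]$ of degree less than $\deg p$. So the image of $\hat\sigma$ in $\fg$ matches $\lambda$. It commutes with the image of $v_{t-\theta}$, which is $v_p$. Theorem \ref{main} now applies.
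\end{proof}

\begin{cor}\label{real}
Let $k=\bar\Q\cap\mathbb{R}$. Then $\sM(k(t))$ is spanned by multiple polylogarithms with arguments in $k(t)$. That is, Goncharov's universality conjecture holds for this field.
\end{cor}

\begin{proof}
Every irreducible polynomial over $k$ has degree at most two.
\end{proof}

\begin{rem}
The proof uses both halves of Theorem \ref{KRS}. Surjectivity over $k$ accounts for the constants. Injectivity over the quadratic residue fields is what allows integrals such as \eqref{example} to descend.
\end{rem}

\subsection{Arrangements of conics}

For a finitely generated extension $K$ of $\C$, put $V_K=(K^\times/\C^\times)\otimes\Q$. A tensor in $V_K^{\otimes n}$ is \emph{integrable} if it is killed by applying $f\otimes g\mapsto d\log f\wedge d\log g$ in any two adjacent places. Integrable tensors form a Hopf algebra under shuffle product and deconcatenation. Let $\sS(K)$ be its Lie coalgebra of indecomposables. The dual Lie algebra is generated by $V_K^*$. Its relations are the elements of $\Lambda^2V_K^*$ that vanish on the kernel of $\Lambda^2V_K\to\Omega^2_{K/\C}$. If $K$ has transcendence degree one, it is free.

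For a tuple $x$ in $K$, substitute $x_i-x_j$ for $[ij]$ in the universal symbol, and drop the words in which some difference is zero. This gives the symbol $C(x)\in\sS(K)$ of the correlator. These elements make $\sS(K)$ a realization. Indeed, each identity to be checked involves finitely many elements of $K$. After embedding the field that they generate over $\Q$ in $\C$, it is the symbol of the same identity for Hodge correlators.

\begin{thm}\label{conics}
Let $P_1,\dots,P_m\in\C[s,t]$ be irreducible polynomials of degree at most two in $t$, each of which defines a rational curve.
\begin{enumerate}
\item Modulo shuffle products, every integrable tensor in the letters $P_i$ is a linear combination of symbols $C(z_0,\dots,z_n)$, where the $z_i\in\C(s)[t]$ have degree at most two in $t$.
\item Every homotopy invariant iterated integral of the forms $d\log P_i$ is, locally on a dense Zariski open set, a polynomial with complex coefficients in logarithms and multiple polylogarithms of elements of $\C(s,t)$.
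\end{enumerate}
\end{thm}

\begin{proof}
Take $F=\C(s)$, $K=F(t)$ and $\sL=\sS(K)$. We begin with any rational function field $E=\C(u)$. By (S2), the symbol of $C(u,a_1,\dots,a_n)$ with $a_i\in\C$ is $(u-a_1)\otimes\dots\otimes(u-a_n)$. These words span $\sS(E)$, subject only to the shuffle relations. Together with (R3) and Lemma \ref{split}, this shows that
\begin{equation}\label{rational}
\sG(E)/\operatorname{im}\sG(\C)\longrightarrow\sS(E)
\end{equation}
is an isomorphism. In particular, $\sL^0=\sS(F)$ is spanned by correlators.

Next let $p$ be a prime of degree at most two whose residue field $E$ is rational over $\C$. We show that $p$ is tame. Suppose that $\lambda$ is matched by an element of $\fg$. Correlators with entries in $\C$ have zero symbol, so $\lambda$ kills them. By \eqref{rational}, $\lambda$ is then an element of the free Lie algebra $\sS(E)^*$.

Define $\mathrm{sp}:V_K\to V_E$ by reducing $fp^{-v_p(f)}$ modulo $p$. Its dual extends to a homomorphism $\sS(E)^*\to\fg$. Nonzero polynomials of degree less than $\deg p$ are units at $p$, so the image of $\lambda$ matches $\lambda$. If $\sum d\log f_l\wedge d\log g_l=0$, then taking the residue along $p$ gives
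\[
\sum\bigl(v_p(f_l)\,\mathrm{sp}(g_l)-v_p(g_l)\,\mathrm{sp}(f_l)\bigr)=0\quad\text{in }V_E .
\]
This says that $v_p$ commutes with the images of the generators of $\sS(E)^*$. Hence it commutes with the image of $\lambda$, and $p$ is tame.

Linear primes have residue field $\C(s)$. So Theorem \ref{main} applies to the set $\Sigma$ consisting of the linear primes and the primes defined by those $P_i$ that are quadratic in $t$. This proves (1).

For (2), note that logarithmic forms inject into cohomology. So the linear relations among the forms $d\log P_i\wedge d\log P_j$ are defined over $\Q$, and it is enough to treat integrable tensors with rational coefficients. Tuples of distinct polynomials $z_i$ as in (1) define rational maps to configuration spaces of points on the line. The pullbacks of all integrable tensors along these maps generate a Hopf subalgebra. By (1), and the correspondence between Hopf subalgebras and Lie subcoalgebras, it contains every integrable tensor in the letters $P_i$. Iterated integration from a general base point is an algebra homomorphism. Finally, iterated integrals on these configuration spaces are polynomials in logarithms and multiple polylogarithms of rational functions of the coordinates \cite{Br1}.
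\end{proof}

\begin{eg}
Lines and irreducible conics satisfy the hypothesis. Thus the theorem covers every alphabet in two variables whose letters have total degree at most two, however the conics meet.
\end{eg}

\begin{eg}
Let $Y$ be the blow-up of the plane in $r$ general points, with $1\le r\le7$. Take $s$ to be the projection from one of these points. Each exceptional curve of $Y$ is rational and meets a general fiber in at most two points. So the theorem applies to the complement of the $27$ lines on a smooth cubic surface, and to the complement of the $56$ exceptional curves on a del Pezzo surface of degree two.
\end{eg}

\begin{rem}
Theorem \ref{conics} does not use Theorem \ref{KRS}, since \eqref{rational} takes its place. On a general variety, iterated integrals of logarithmic forms need not be polylogarithms \cite{BD}.
\end{rem}

\section{Outlook and future work}\label{outlook}

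The universality conjecture for $\Q(t)$ remains open. Three questions seem to us the natural next steps.

\begin{enumerate}
\item Section \ref{line} and Lemma \ref{remainder} hold for every $d$. What we lack for $d\ge3$ is Proposition \ref{stabilizer}. Its proof multiplies two remainders modulo $p$, and the product can have degree $2d-2$. This exceeds $d$ as soon as $d\ge3$. Do the relations (R4) over the residue field still follow from functional equations of degree at most $d$?
\item The rationality of the curves in Theorem \ref{conics} is used only through \eqref{rational}. A presentation by (R1)--(R4) for other function fields would extend the method to more general divisors and to more variables.
\item Our proofs are dual to the statements they establish, and they give no bound on the number of correlators needed. It would be useful to have short explicit formulas for integrals such as \eqref{example}, and to represent them by graph cycles in the sense of \cite{AP}.
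\end{enumerate}

\end{document}
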